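\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{titlesec}
\titleformat{\section}{\normalfont\Large\scshape\centering}{\thesection}{0.5em}{}
\titleformat{\subsection}{\normalfont\large\scshape\centering}{\thesubsection}{0.3em}{}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Gsc}{\widehat G_{\mathrm{sc}}}
\newcommand{\Mper}{\widehat M_{\mathrm{per}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
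\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The unitary dual of boundary-transitive groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the unitary dual, with its Fell topology, of every closed group of automorphisms of a thick locally finite tree that is $2$-transitive on the boundary. It is a disjoint union of isolated points, circles and copies of the dual of the infinite dihedral group. The isolated points are induced from an explicit family of representations of the maximal compact subgroups. The other components are indexed by the finite orbits of the Weyl group on the dual of the fixator of a line. As a consequence, we obtain the uniform admissibility theorem of Houdayer and Morando with an optimal constant.
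\end{abstract}

\section{Introduction}

Throughout, groups are second countable, and representations are continuous and unitary unless they are called smooth. We write $\widehat G$ for the unitary dual of $G$, and $[\pi|_K:\tau]$ for the multiplicity in $\pi$ of an irreducible representation $\tau$ of a compact subgroup $K$. A totally disconnected locally compact group $G$ is \textbf{uniformly admissible} if $\sup_{\pi\in\widehat G}\dim\cH_\pi^U$ is finite for each compact open subgroup $U$. Such a group is CCR, hence of type~I. Let $T$ be a $(d_0,d_1)$-semi-regular tree with $d_0,d_1\geq3$. We call $G\leq\Aut(T)$ \textbf{boundary-transitive} if it is closed, non-compact and transitive on $\partial T$. By \cite[Lemma 3.1.1]{BM00}, these are the closed subgroups that are $2$-transitive on $\partial T$.

Nebbia \cite{Neb99} conjectured that boundary-transitive groups are CCR. For algebraic groups this is a theorem of Bernstein \cite{Bern74}. For $\Aut(T)$ and for groups with Tits' independence property it follows from the classification of their irreducible representations \cite{Ols77,FN91,Ama03}. Semal \cite{Sem24} obtained such a classification for the Radu groups, and so proved the conjecture for an asymptotically dense set of degrees. Houdayer and Morando \cite{HM26} have recently shown that all boundary-transitive groups are uniformly admissible. They prove that the group von Neumann algebra is amenable, then that it is of type~I, and conclude with polynomial identities. That argument does not list the irreducible representations.

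In this paper we classify the irreducible representations of every boundary-transitive group. The proof is independent of \cite{HM26}. One consequence is the analogue for trees of Harish-Chandra's bound on the multiplicities of $K$-types in semisimple Lie groups (see \cite{God52}).

\begin{theoremletter}\label{thmA}
Let $G\leq\Aut(T)$ be boundary-transitive, let $K$ be the stabilizer of a vertex of degree $\max(d_0,d_1)$ and let $\pi\in\widehat G$. For every $\tau\in\widehat K$ and every compact open subgroup $U\leq G$,
\[
[\pi|_K:\tau]\leq\dim\tau\qquad\text{and}\qquad\dim\cH_\pi^U\leq\frac{\vol(K)}{\vol(U)}.
\]
The same bounds hold for all algebraically irreducible smooth representations.
\end{theoremletter}

Here $\vol$ is a Haar measure. For no $G$ can the constant $\vol(K)$ be lowered, since equality holds when $U=K$ and $\cH_\pi^K\neq0$.

We turn to the classification. Irreducible representations with a non-zero vector invariant under the fixator of an edge are called \textbf{spherical} or \textbf{special}, and they have long been known for all boundary-transitive groups \cite{Mat77,Ols77,FN91}. The problem concerns the remaining ones, which are called \textbf{cuspidal}. We call an irreducible representation \textbf{supercuspidal} if it has a non-zero compactly supported matrix coefficient, and we write $\Gsc$ for the set of these representations. In \cite{Ols77,Ama03,Sem24} all cuspidal representations turn out to be supercuspidal. This already fails for $\mathrm{PGL}_2(\mathbb Q_p)$, so the general answer has two parts.

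If $G$ inverts an edge, we replace $T$ by its barycentric subdivision. From now on $G$ therefore preserves the types of the vertices. Fix a bi-infinite geodesic $\Sigma=(x_k)_{k\in\Z}$ and the following notation.
\begin{itemize}
\item $K_0$ and $K_1$ are the stabilizers of $x_0$ and $x_1$, and $I=K_0\cap K_1$.
\item $M$ and $\cN$ are the pointwise and the setwise stabilizer of $\Sigma$. The \textbf{Weyl group} $W=\cN/M$ is the infinite dihedral group $D_\infty$.
\item $a\in\cN$ satisfies $ax_k=x_{k+2}$ for all $k$. Its \textbf{contraction group} is $\con(a)=\{g\in G\mid a^kga^{-k}\to1\text{ as }k\to+\infty\}$.
\end{itemize}
The formula $(n\sigma)(m)=\sigma(n^{-1}mn)$ defines an action of $W$ on $\widehat M$. We call $\sigma\in\widehat M$ \textbf{periodic} if its orbit is finite, and write $\sigma\in\Mper$. Its stabilizer $W_\sigma$ is then isomorphic to $\Z$ or to $D_\infty$.

\begin{theoremletter}\label{thmB}
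For every boundary-transitive group $G$, the space $\Gsc$ is discrete and there is a homeomorphism
\[
\widehat G\;\cong\;\Gsc\;\sqcup\bigsqcup_{\sigma\in W\backslash\Mper}\widehat{W_\sigma}.
\]
More precisely, each $\sigma\in\Mper$ determines a representation $\lambda\in\widehat I$ whose Hecke algebra is $*$-isomorphic to $\C[W_\sigma]$. The component indexed by $\sigma$ consists of the $\pi\in\widehat G$ containing $\lambda$, and such a $\pi$ corresponds to the representation of $W_\sigma$ on $\Hom_I(\lambda,\pi)$.

Moreover, $C^*(G)$ is Morita equivalent to $c_0(\Gsc)\oplus\bigoplus_\sigma C^*(W_\sigma)$. The category of smooth representations of $G$ is equivalent to the product of the categories of $\C[W_\sigma]$-modules and of one copy of the category of vector spaces for each element of $\Gsc$.
\end{theoremletter}

The dual of $\Z$ is a circle, and that of $D_\infty$ is an open interval with two limit points at each end. The trivial representation of $M$ contributes one copy of the latter, made of the spherical and special representations.

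It remains to describe $\Gsc$. For $\lambda\in\widehat I$ put $\lambda^{(i)}=\Ind_I^{K_i}\lambda$. Consider the equivalence relation on $\widehat K_0\sqcup\widehat K_1$ generated by $\lambda^{(0)}\sim\lambda^{(1)}$, for those $\lambda$ such that both are irreducible, and call its classes \textbf{packets}. A packet is \textbf{saturated} if it contains no $\lambda^{(i)}$ for which $\lambda^{(1-i)}$ is reducible. For instance, a representation that is not induced from $I$ forms a saturated packet by itself. We call $\tau\in\widehat K_i$ \textbf{standard} if its packet is saturated and it has no non-zero vector invariant under $K_i\cap\con(a)$.

\begin{theoremletter}\label{thmC}
Let $G$ be boundary-transitive. For $\tau\in\widehat K_i$, the representation $\Ind_{K_i}^G\tau$ is irreducible if and only if $\tau$ is standard. Induction gives a bijection from the set of packets of standard representations onto $\Gsc$.
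\end{theoremletter}

As in \cite{Sem24}, the dual of $G$ is thus expressed through representations of compact groups. We also see exactly when the picture found in \cite{Ols77,Ama03,Sem24} persists.

\begin{corollaryletter}\label{corD}
For a boundary-transitive group, the following are equivalent.
\begin{enumerate}
\item Every cuspidal representation is induced from a compact open subgroup.
\item Every cuspidal representation is square-integrable.
\item The only periodic representation of $M$ is the trivial one.
\end{enumerate}
\end{corollaryletter}

The starting point of the proofs is that the intertwining numbers between two representations of $I$ count paths in a directed graph. These numbers are bounded independently of the length of the paths, which forces the cycles of the graph to be disjoint and mutually inaccessible. The cycles account for the components $\widehat{W_\sigma}$, and everything else is supercuspidal.

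Several ideas come from earlier work. Slow growth is also the first step of \cite{HM26}, where it gives amenability, and the relation between growth and cycles in a graph goes back to Ufnarovskii \cite{Ufn82}. Theorem~\ref{thmB} is modelled on the theory of reductive $p$-adic groups: Bernstein's decomposition \cite{Bern84}, types \cite{BK98}, transfer of unitarity \cite{Ciu18} and extended quotients \cite{ABPS}. Our passage from $\sigma$ to $\lambda$ is akin to the induction functors of \cite{CMO19}. The closest precedent for Theorem~\ref{thmC} is Weissman's induction theorem for equivariant sheaves on trees \cite{Wei19}, which shows that the supercuspidal representations of rank one $p$-adic groups are compactly induced; see also \cite{JW26}. What Theorem~\ref{thmC} adds to compact induction is the description of the inducing data and of their equivalence. Its proof adapts Bergman's transfer argument for modules over coproducts of rings \cite{Berg74}.

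\subsection*{Structure of the paper}
Section~\ref{sec:groups} collects the geometric facts we need and proves a product formula for intertwiners. Section~\ref{sec:blocks} decomposes the Hecke algebra and proves Theorem~\ref{thmB}. Section~\ref{sec:sc} contains the proofs of Theorem~\ref{thmC} and Corollary~\ref{corD}. Theorem~\ref{thmA} is deduced from the classification in Section~\ref{sec:mult}.

\section{The groups and their Hecke algebras}\label{sec:groups}

Let $G$ be boundary-transitive, with the tree subdivided if necessary. This section sets up the tools used in the rest of the paper. From now on $d_i=[K_i:I]\geq2$ denotes the degree of $x_i$.

\subsection{Geometry}

By \cite[Lemma 3.1.1]{BM00}, the stabilizer of a vertex is transitive on each sphere around that vertex. This remains true after subdivision, because $G$ then inverts every edge of the original tree. Hence $G$ is transitive on the geodesic segments of a given length starting at a vertex of a given type. Since stabilizers are compact, $G$ is also transitive on the bi-infinite geodesics $(y_k)_{k\in\Z}$ such that $y_0$ has the type of $x_0$. In particular, $W$ is generated by the reflections $s_0,s_1$ of $\Sigma$ in $x_0,x_1$, and is simply transitive on the edges of $\Sigma$.

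We identify edges with their midpoints when measuring distances. Put $\epsilon=\{x_0,x_1\}$ and $\ell(g)=d(\epsilon,g\epsilon)$. The function $\ell$ is subadditive and $I$-bi-invariant, and it induces the word length on $W$. A \textbf{translation} is an element of $\cN$ or $W$ of even non-zero length. It is \textbf{positive} if it moves $\Sigma$ in the same direction as $a$. The transitivity properties above give
\[
G=\bigsqcup_{w\in W}IwI=\bigsqcup_{k\geq0}K_0a^kK_0,\qquad K_i=I\sqcup Is_iI,
\]
and $IwIw'I=Iww'I$ whenever $\ell(ww')=\ell(w)+\ell(w')$.

Let $I^-$ and $I^+$ be the fixators of $(x_k)_{k\leq1}$ and $(x_k)_{k\geq0}$. Then
\begin{equation}\label{eq:iwahori}
I=I^-I^+=I^+I^-,\qquad I^-\cap I^+=M.
\end{equation}
Indeed, for $g\in I$ the sequence $\dots,x_{-1},x_0,x_1,gx_2,gx_3,\dots$ is a geodesic. It is the image of $\Sigma$ under some $h\in I^-$, and $h^{-1}g\in I^+$.

The group $G$ is generated by $K_0$ and $K_1$, so it is unimodular. We normalize the Haar measure by $\vol(I)=1$.

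\subsection{Intertwiners}

Let $\cA$ be the convolution algebra of locally constant compactly supported functions on $G$. It carries the involution $f^*(g)=\overline{f(g^{-1})}$ and the trace $f\mapsto f(1)$, and $(f'^*f)(1)$ is the inner product of $f$ and $f'$ in $L^2(G)$. Smooth representations of $G$ are the same as non-degenerate $\cA$-modules. In a product, an element of $G$ stands for its Dirac mass. For a compact open subgroup $U$ we put $e_U=\vol(U)^{-1}1_U$.

Let $H$ be a compact open subgroup and $(\theta,V_\theta)\in\widehat H$. Fix a unit vector $v_\theta$, and let $e_\theta\in\cA$ be supported in $H$ and given there by
\[
e_\theta(h)=\frac{\dim\theta}{\vol(H)}\langle v_\theta,\theta(h)v_\theta\rangle .
\]
The following facts are standard consequences of Schur orthogonality. The function $e_\theta$ is a minimal projection of the subalgebra of functions supported in $H$. In any representation $\pi$ of $G$, the rank of $\pi(e_\theta)$ is $[\pi|_H:\theta]$. The module $\cA e_\theta$ is the smooth representation compactly induced from $\theta$, and its completion $L^2(G)e_\theta$ is $\Ind_H^G\theta$. The algebra $e_\theta\cA e_\theta$ is the \textbf{Hecke algebra} of $\theta$.

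Given a second pair $(H',\theta')$, the elements $f\in e_\theta\cA e_{\theta'}$ correspond bijectively to the compactly supported functions $\Phi_f:G\to\Hom(V_{\theta'},V_\theta)$ such that $\Phi_f(hgh')=\theta(h)\Phi_f(g)\theta'(h')$, through
\[
f(g)=\sqrt{\dim\theta\dim\theta'}\,\langle v_\theta,\Phi_f(g)v_{\theta'}\rangle .
\]
This correspondence is conjugate-linear and respects convolution. The map $f\mapsto\Phi_f(g)$ identifies the elements of $e_\theta\cA e_{\theta'}$ supported in $HgH'$ with the space of \textbf{intertwiners}
\[
\cI_g(\theta,\theta')=\{X:V_{\theta'}\to V_\theta\mid\theta(h)X=X\theta'(g^{-1}hg)\ \ \forall h\in H\cap gH'g^{-1}\}.
\]

\begin{lemma}\label{lem:fact}
Let $H$ be a profinite group, let $A,B$ be closed subgroups with $H=AB$, and let $\alpha,\beta$ be finite-dimensional representations of $A,B$. Composition of maps is an isomorphism
\[
\bigoplus_{\nu\in\widehat H}\Hom_A(\nu,\alpha)\otimes\Hom_B(\beta,\nu)\longrightarrow\Hom_{A\cap B}(\beta,\alpha).
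\]
\end{lemma}

\begin{proof}
Consider the locally constant functions $F:H\to\Hom(V_\beta,V_\alpha)$ such that $F(xhy)=\alpha(x)F(h)\beta(y)$ for $x\in A$ and $y\in B$. By the Peter--Weyl theorem, sending $X\otimes Y$ to $h\mapsto X\nu(h)Y$ identifies the left-hand side with the space of these functions. Since $H=AB$, evaluation at $1$ identifies that space with the right-hand side.
\end{proof}

For $w\in W$, let $\cA_w\subseteq\cA$ be the space of functions supported in $IwI$.

\begin{lemma}\label{lem:prod}
Let $n,n'\in\cN$ have images $w,w'\in W$ with $\ell(ww')=\ell(w)+\ell(w')$, and let $\lambda,\mu\in\widehat I$. Composition is an isomorphism
\[
\bigoplus_{\nu\in\widehat I}\cI_n(\lambda,\nu)\otimes\cI_{n'}(\nu,\mu)\longrightarrow\cI_{nn'}(\lambda,\mu).
\]
If $f\in e_\lambda\cA_we_\nu$ and $f'\in e_\nu\cA_{w'}e_\mu$ are non-zero, then $ff'$ is a non-zero element of $\cA_{ww'}$.
\end{lemma}

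\begin{proof}
Put $A=I\cap n^{-1}In$ and $B=I\cap n'In'^{-1}$. The edge $\epsilon$ lies between $n^{-1}\epsilon$ and $n'\epsilon$. Hence $A\cap B=n^{-1}In\cap n'In'^{-1}$, and one of $A,B$ contains $I^-$ while the other contains $I^+$. By \eqref{eq:iwahori}, Lemma~\ref{lem:fact} applies with $\alpha(h)=\lambda(nhn^{-1})$ and $\beta(h)=\mu(n'^{-1}hn')$. This gives the first claim.

Next, $\Phi_{ff'}(nn')=\sum_{gI\in G/I}\Phi_f(g)\Phi_{f'}(g^{-1}nn')$. The only edge at distance $\ell(w)$ from $\epsilon$ and $\ell(w')$ from $nn'\epsilon$ is $n\epsilon$. The sum is therefore $\Phi_f(n)\Phi_{f'}(n')$, which is non-zero by the first claim.
\end{proof}

Define matrices indexed by $\widehat I$ by $S_w(\lambda,\mu)=\dim e_\lambda\cA_we_\mu=\dim\cI_n(\lambda,\mu)$, where $n$ lifts $w$. Then $S_1$ is the identity, $S_{w^{-1}}$ is the transpose of $S_w$, and
\begin{gather}
S_{ww'}=S_wS_{w'}\quad\text{if }\ell(ww')=\ell(w)+\ell(w'),\label{eq:mult}\\
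S_w(\lambda,\mu)\leq\dim\lambda\,\dim\mu\quad\text{for all }w\in W.\label{eq:bound}
\end{gather}

\subsection{Tidy subgroups}

For a compact open subgroup $U$ put
\[
U_+=\bigcap_{k\geq0}a^kUa^{-k},\qquad U_-=\bigcap_{k\geq0}a^{-k}Ua^k,\qquad U_0=U_+\cap U_-.
\]
One calls $U$ \textbf{tidy above} if $U=U_-U_+$. We use two general results on metrizable totally disconnected locally compact groups.

\begin{theorem}[{\cite[Lemma 1]{Wil94}, \cite[Theorem 3.8]{BW04}}]\label{thm:willis}
Every compact open subgroup contains a compact open subgroup that is tidy above. If $H$ is a compact subgroup normalized by $a$ and if $a^kga^{-k}H\to H$ in $G/H$ as $k\to+\infty$, then $g\in\con(a)H$.
\end{theorem}

Let $U$ be tidy above and $j,k\geq0$. Since $a^jU_-a^{-j}$ and $a^{-k}U_+a^k$ lie in $U$, we have $Ua^jUa^kU=Ua^{j+k}U$. Furthermore, the groups $a^jU_-a^{-j}$ decrease to $U_0$, so $U_-\subseteq\con(a)U_0$. As $a$ normalizes $\con(a)$ and $U_0$, we obtain for all $k\geq1$
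\begin{equation}\label{eq:tidy}
(e_Uae_U)^k=e_Ua^ke_U\qquad\text{and}\qquad a^{-k}Ua^k\subseteq\con(a)\,U.
\end{equation}

\section{The components of the unitary dual}\label{sec:blocks}

We keep the notation of Section~\ref{sec:groups}. Our goal here is Theorem~\ref{thmB}. We single out a family of representations of $I$, use it to decompose $\cA$ and $C^*(G)$, and finally identify it with $\Mper$.

\subsection{Recurrent representations}

\begin{definition}
A representation $\lambda\in\widehat I$ is \textbf{recurrent} if $S_t(\lambda,\lambda)\neq0$ for some translation $t\in W$. We denote by $\cR$ the set of recurrent representations.
\end{definition}

\begin{proposition}\label{prop:action}
There is an action of $W$ on $\cR$ such that, for $\lambda,\mu\in\cR$, the number $S_w(\mu,\lambda)$ is $1$ if $\mu=w\lambda$ and $0$ otherwise. Every stabilizer $W_\lambda$ has finite index in $W$.
\end{proposition}

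\begin{proof}
Consider the directed multigraph with vertex set $\widehat I\times\Z/2\Z$ and with $S_{s_i}(\lambda,\mu)$ arrows from $(\lambda,i)$ to $(\mu,i+1)$. By \eqref{eq:mult}, the number of paths of length $k$ from $(\lambda,i)$ to $(\mu,i+k)$ is $S_w(\lambda,\mu)$, where $w=s_is_{i+1}\cdots s_{i+k-1}$. Since $S_t(\lambda,\lambda)=S_{t^{-1}}(\lambda,\lambda)$, the vertices lying on a closed path of positive length are exactly those of $\cR\times\Z/2\Z$. Call them recurrent.

Let $\gamma$ be a closed path of positive length based at a vertex $u$, and let $\beta$ be a path from $u$ to a recurrent vertex $v$. We claim that $\beta$ is an initial segment of $\gamma\gamma\gamma\cdots$. Choose a closed path $\delta$ of positive length based at $v$. Passing to powers, we may assume that $\gamma$ and $\delta$ have the same length and are longer than $\beta$. The paths $\gamma^j\beta\delta^{k-j}$, for $0\leq j\leq k$, have the same length and the same endpoints. By \eqref{eq:bound}, two of them coincide when $k$ is large, say those with indices $j<j'$. Cancelling $\gamma^j$ shows that $\beta$ is an initial segment of $\gamma$, as claimed.

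So, for each recurrent vertex and each $k$, exactly one path of length $k$ leads from it to a recurrent vertex, and all vertices on this path are recurrent. In particular, each row of the restriction of $S_{s_i}$ to $\cR\times\cR$ has a single non-zero entry, equal to $1$. Being symmetric, this restriction is the matrix of an involution of $\cR$. The two involutions define an action of $W$. Since paths between recurrent vertices stay in $\cR\times\Z/2\Z$, the restriction of $S_w$ is the matrix of $w$. Finally, $W_\lambda$ contains a translation by the definition of $\cR$.
\end{proof}

\begin{proposition}\label{prop:algebra}
Let $\lambda,\mu\in\cR$. If $\mu\notin W\lambda$, then $e_\mu\cA e_\lambda=0$. If $\mu\in W\lambda$, then $\cA e_\mu\cA=\cA e_\lambda\cA$. Moreover, there is a $*$-isomorphism $\C[W_\lambda]\to e_\lambda\cA e_\lambda$ that sends each $w\in W_\lambda$ to a function supported in $\{g\mid\ell(g)\leq\ell(w)\}$.
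\end{proposition}

\begin{proof}
The first claim follows from Proposition~\ref{prop:action}. Let $O$ be the finite set $W\lambda$, let $\nu\in O$ and let $s=s_i$. The functions in $e_\nu\cA e_\nu$ supported in $K_i$ form a $C^*$-algebra $D_\nu$ of dimension $1+S_s(\nu,\nu)$.

If $s\nu=\nu$, then $D_\nu\cong\C^2$, and we let $u_{s,\nu}$ be a non-scalar self-adjoint unitary of $D_\nu$. If $s\nu\neq\nu$, then $D_\nu=\C e_\nu$ and $D_{s\nu}=\C e_{s\nu}$. A suitably normalized element $y$ of the line $e_{s\nu}\cA_se_\nu$ then satisfies $y^*y=e_\nu$ and $yy^*=e_{s\nu}$. We make one such choice for each pair $\{\nu,s\nu\}$ and put $u_{s,\nu}=y$ and $u_{s,s\nu}=y^*$. In all cases, $u_{s,\nu}$ lies in $\cA_1\oplus\cA_s$ and has a non-zero component in $\cA_s$.

The elements $u_s=\sum_{\nu\in O}u_{s,\nu}$ are self-adjoint unitaries of $e_O\cA e_O$, where $e_O=\sum_{\nu\in O}e_\nu$. They define a homomorphism $w\mapsto u_w$ from $W$ to the unitary group of this algebra, and $u_we_\nu=e_{w\nu}u_w$. This proves the second claim. It also shows that $w\mapsto u_we_\lambda$ extends to a $*$-homomorphism $\C[W_\lambda]\to e_\lambda\cA e_\lambda$.

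Expand $u_we_\lambda$ along the reduced word for $w$. By Lemma~\ref{lem:prod}, it is the sum of a non-zero element of $\cA_w$ and of a function supported in $\{\ell<\ell(w)\}$. By Proposition~\ref{prop:action}, $e_\lambda\cA e_\lambda$ is the direct sum of the lines $e_\lambda\cA_we_\lambda$ with $w\in W_\lambda$. Hence the $u_we_\lambda$ with $w\in W_\lambda$ form a basis of it.
\end{proof}

We fix these isomorphisms once and for all. As $W_\lambda$ is infinite, every non-zero one-sided ideal of $e_\lambda\cA e_\lambda$ is infinite-dimensional.

\subsection{Decomposition into blocks}

Let $\cJ=\sum_{\lambda\in\cR}\cA e_\lambda\cA$ and let $\cC$ be its orthogonal complement in $\cA$. Both are self-adjoint two-sided ideals.

\begin{lemma}\label{lem:long}
If $U\leq I$ is tidy above, then $e_Ua^ke_U\in\cJ$ for all large $k$.
\end{lemma}

\begin{proof}
Write $e_U=p_1+\dots+p_r$, where each $p_j$ is a minimal projection of $\cA_1$. Thus $p_j$ is equivalent in $\cA_1$ to $e_{\nu_j}$ for some $\nu_j\in\widehat I$. Let $t$ be the image of $a$ in $W$ and put $b=e_Uae_U\in\cA_t$. By \eqref{eq:tidy}, $e_Ua^ke_U=b^k$ is the sum of the products $p_{j_0}bp_{j_1}\cdots bp_{j_k}$. If $k\geq r$, some index $j$ occurs twice in each product. If the product is non-zero, it follows that $p_j\cA_{t^m}p_j\neq0$ for some $m\geq1$. Then $\nu_j$ is recurrent, so $p_j$ and the product lie in $\cJ$.
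\end{proof}

\begin{theorem}\label{thm:blocks}
We have $\cA=\cJ\oplus\cC$, and $e_U\cC e_U$ is finite-dimensional for every compact open subgroup $U$. Furthermore:
\begin{enumerate}
\item $\cJ$ is the orthogonal direct sum of the ideals $\cA e_\lambda\cA$ with $\lambda\in W\backslash\cR$;
\item $\cC$ is an orthogonal direct sum of ideals $\cA p\cA$, where $p$ is a projection such that $p\cA p=\C p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $U$, choose an open normal subgroup of $K_0$ contained in $U\cap I$, and inside it a subgroup $U'$ that is tidy above. For $g=ha^kh'$ with $h,h'\in K_0$ we have
\[
e_Uge_U=e_Uh\,(e_{U'}a^ke_{U'})\,h'e_U .
\]
By Lemma~\ref{lem:long}, the space $e_U\cJ e_U$ therefore contains all but finitely many elements of the orthogonal basis $(1_{UgU})$ of $e_U\cA e_U$. Hence $e_U\cA e_U$ is the direct sum of $e_U\cJ e_U$ and of its orthogonal complement, which is finite-dimensional. That complement is $e_U\cC e_U$, because $\langle f,f'\rangle=\langle f,e_Uf'e_U\rangle$ when $f$ is $U$-bi-invariant. Letting $U$ vary gives $\cA=\cJ\oplus\cC$.

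Two self-adjoint ideals with zero product are orthogonal, so assertion~1 follows from Proposition~\ref{prop:algebra}. The ideal $\cC$ is generated by the minimal projections $p$ of the finite-dimensional $C^*$-algebras $e_U\cC e_U$, and these satisfy $p\cA p=\C p$. If $p,q$ are two of them, then either $p\cA q=0$, or $p\cA q$ contains an element $y$ with $yy^*=p$ and $y^*y=q$. The ideals $\cA p\cA$ and $\cA q\cA$ are orthogonal in the first case and equal in the second. This proves assertion~2.
\end{proof}

We call the ideals in assertions 1 and 2 the \textbf{blocks} of $\cA$. Let $\cB=\cA e\cA$ be a block, with $e=e_\lambda$ or $e=p$. Standard Morita theory has two consequences.

First, a smooth representation $V$ is the direct sum of its components $\cB V$, and $V\mapsto eV$ is an equivalence from non-degenerate $\cB$-modules to $e\cA e$-modules.

Second, $C^*(G)$ is the $c_0$-direct sum of the closures of the blocks, and $e$ is a full projection of the closure of $\cB$. That closure is thus Morita equivalent to $eC^*(G)e$ (see \cite[Chapter 3]{RW98}). The $\pi\in\widehat G$ with $\pi(e)\neq0$ are said to belong to $\cB$. They form an open and closed subset of $\widehat G$, which $\pi\mapsto\pi(e)\cH_\pi$ maps homeomorphically onto the spectrum of $eC^*(G)e$.

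\begin{lemma}\label{lem:sc}
Exactly one $\pi\in\widehat G$ belongs to a block $\cA p\cA\subseteq\cC$, namely $L^2(G)p$. The representations obtained in this way are exactly the supercuspidal ones.
\end{lemma}

\begin{proof}
Uniqueness holds since $pC^*(G)p=\C p$. In $L^2(G)p$, the range of $p$ is the line spanned by the cyclic vector $p$. So this representation is irreducible, and the coefficient of $p$ is compactly supported.

Suppose now that $\pi$ is supercuspidal and that $E=\pi(e_\lambda)\cH_\pi\neq0$ for some $\lambda\in\cR$. The space $E$ carries an irreducible representation of $W_\lambda$, so it is finite-dimensional. Put $c_{\xi,\eta}(g)=\langle\eta,\pi(g)\xi\rangle$, so that $f\,c_{\xi,\eta}\,f'^*=c_{\pi(f')\xi,\pi(f)\eta}$ for $f,f'\in\cA$. For every non-zero $\xi\in\cH_\pi$, the space $\pi(e_\lambda\cA)\xi$ is dense in $E$, hence equal to it. As one non-zero coefficient of $\pi$ has compact support, so do all $c_{\xi,\eta}$ with $\xi,\eta\in E$. These functions then span a non-zero finite-dimensional ideal of $e_\lambda\cA e_\lambda$, which is impossible.
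\end{proof}

\subsection{Unitarity}

For $\lambda\in\cR$, the algebra $e_\lambda C^*(G)e_\lambda$ is a completion of $\C[W_\lambda]$, hence a quotient of $C^*(W_\lambda)$. We show by a deformation argument that the quotient map is injective.

\begin{proposition}\label{prop:unitary}
For every $\lambda\in\cR$ we have $e_\lambda C^*(G)e_\lambda\cong C^*(W_\lambda)$.
\end{proposition}

\begin{proof}
Put $e=e_\lambda$. Let $\langle t\rangle$ be the subgroup of elements of even length of $W_\lambda$. For $|z|=1$, let $\omega_z$ be the representation of $W_\lambda$ induced from the character $t\mapsto z$. This is a continuous family of representations of the same dimension, $1$ or $2$. Every irreducible representation of $W_\lambda$ is contained in some $\omega_z$, and all but at most four are equal to some $\omega_z$. The algebra $eC^*(G)e$ is infinite-dimensional, so it has infinitely many irreducible representations. Hence some $\omega_{z_0}$ factors through it.

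We claim that $\omega_z(f^*f)\geq0$ for all $z$ and all $f\in\cA e$. Choose $U$ with $e_Uf=f$, and let $q$ be the component of $e_U$ in the block $\cA e\cA$. It is a projection and $qf=f$. Write $q=\sum_{j=1}^rf_jh_j^*$ with $f_j,h_j\in q\cA e$, where we may take $f_1=f$ and $h_1=0$. Let $\mathbf f$ and $\mathbf h$ be the corresponding row vectors, so that $\mathbf f\mathbf h^*=q=\mathbf h\mathbf f^*$. The $r\times r$ matrices $B=\mathbf f^*\mathbf f$ and $Q=\mathbf h^*\mathbf f$ over $e\cA e$ satisfy
\[
Q^2=Q,\qquad BQ=B,\qquad(\mathbf h^*\mathbf h)B=Q.
\]
Thus the Hermitian matrix $\omega_z(B)$ has the same rank as the idempotent $\omega_z(Q)$, and this rank does not depend on $z$. By continuity, the signature of $\omega_z(B)$ does not depend on $z$ either. Now $B$ is a positive matrix over $eC^*(G)e$, so $\omega_{z_0}(B)\geq0$. Hence $\omega_z(B)\geq0$ for all $z$, and the first diagonal entry gives the claim.

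Let $\xi$ be a unit vector of $\omega_z$ and put $\varphi(g)=\langle\omega_z(ege)\xi,\xi\rangle$. The claim, applied to $f=\sum_jc_jg_je$, shows that the locally constant function $\varphi$ is of positive type. It defines a state of $C^*(G)$ whose value at $y\in e\cA e$ is $\langle\omega_z(y)\xi,\xi\rangle$. Evaluating it at $y^*y$ gives $\|\omega_z(y)\xi\|\leq\|y\|_{C^*(G)}$. So every $\omega_z$ factors through $eC^*(G)e$.
\end{proof}

\subsection{Description of the recurrent representations}

Let $\lambda\in\cR$, let $t\in\cN$ be a translation fixing $\lambda$, and let $X$ span the line $\cI_t(\lambda,\lambda)$. By Lemma~\ref{lem:prod}, $X^k$ spans $\cI_{t^k}(\lambda,\lambda)$ for all $k\geq1$. For large $k$, the image of $X^k$ is therefore a non-zero $M$-invariant subspace $E_t(\lambda)\subseteq V_\lambda$, independent of $k$, on which $X$ is bijective.

The image of a non-zero element of $\cI_n(\lambda,\lambda)$ depends only on $nM$, so $E_t(\lambda)$ depends only on $\lambda$ and on the direction of $t$. Moreover, $X^*$ spans $\cI_{t^{-1}}(\lambda,\lambda)$, so $E_{t^{-1}}(\lambda)=(\ker X^k)^\perp$ for large $k$. Thus $E_t(\lambda)$ and $E_{t^{-1}}(\lambda)$ are two $M$-invariant complements of $\ker X^k$, and they carry equivalent representations of $M$. We denote this representation by $\sigma_\lambda$.

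\begin{proposition}\label{prop:periodic}
The map $\lambda\mapsto\sigma_\lambda$ is a $W$-equivariant bijection from $\cR$ onto $\Mper$. For all $\lambda\in\cR$, $\mu\in\widehat I$ and $w\in W$,
\begin{equation}\label{eq:Mbound}
S_w(\mu,\lambda)\leq[\mu|_M:w\sigma_\lambda].
\end{equation}
\end{proposition}

\begin{proof}
For a translation $t\in\cN$, the subgroups $J_k=t^{-k}It^k\cap t^kIt^{-k}$ of $I$ decrease to $M$. So every neighbourhood of $M$ contains $J_k$ for large $k$.

\emph{Irreducibility and injectivity.} Let $\lambda,\mu\in\cR$, let $t$ be a translation fixing both, and let $X_\lambda,X_\mu$ be as above. Take $k$ so large that $J_k\subseteq M(\ker\lambda\cap\ker\mu)$ and that $X_\mu^k$ has image $E_t(\mu)$. Every $Y\in\Hom_M(E_t(\mu),E_t(\lambda))$ is then $J_k$-equivariant. For $h\in J_k$ we get
\[
\lambda(t^kht^{-k})X_\lambda^kYX_\mu^k=X_\lambda^k\lambda(h)YX_\mu^k=X_\lambda^kY\mu(h)X_\mu^k=X_\lambda^kYX_\mu^k\,\mu(t^{-k}ht^k).
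\]
Thus $Y\mapsto X_\lambda^kYX_\mu^k$, which is injective, takes its values in $\cI_{t^{2k}}(\lambda,\mu)$. This space has dimension $1$ if $\lambda=\mu$ and $0$ otherwise. Hence the $\sigma_\lambda$ are irreducible and pairwise inequivalent.

\emph{The inequality.} Let $n$ lift $w$. Choose a translation $t$ fixing $\lambda$, in the direction for which $\ell(nt)=\ell(n)+\ell(t)$. If $Z\in\cI_n(\mu,\lambda)$ is non-zero, then $ZX_\lambda^k\neq0$ for all $k$ by Lemma~\ref{lem:prod}. So restriction to $E_t(\lambda)$ embeds $\cI_n(\mu,\lambda)$ in $\Hom_M(w\sigma_\lambda,\mu)$.

\emph{Equivariance.} In the previous step take $w=s_i$ and $\mu=s_i\lambda$. The translation $t'=ntn^{-1}$ fixes $\mu$; let $X'$ span $\cI_{t'}(\mu,\mu)$. Lengths add on both sides of $nt^k=t'^kn$, so $ZX_\lambda^k$ and $X'^kZ$ span the same line $\cI_{nt^k}(\mu,\lambda)$. Hence $Z$ restricts to a non-zero map $E_t(\lambda)\to E_{t'}(\mu)$, and $\sigma_{s_i\lambda}\cong s_i\sigma_\lambda$. In particular, each $\sigma_\lambda$ is periodic.

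\emph{Surjectivity.} Let $\sigma\in\Mper$. Choose a positive translation $t\in\cN$ and a unitary $C$ with $\sigma(m)C=C\sigma(t^{-1}mt)$ for $m\in M$. Choose an open normal subgroup $U$ of $I$ with $U\cap M\leq\ker\sigma$, and extend $\sigma$ to a representation $\tilde\sigma$ of $MU$ that is trivial on $U$. The identity $\tilde\sigma(h)C=C\tilde\sigma(t^{-1}ht)$ holds on a neighbourhood of $M$, hence on some $J_k$. The formulas
\[
\sigma^+(h)=C^k\tilde\sigma(t^{-k}ht^k)C^{-k},\qquad\sigma^-(h)=C^{-k}\tilde\sigma(t^kht^{-k})C^k
\]
define extensions of $\sigma$ to $I^+$ and to $I^-$. They satisfy
\begin{equation}\label{eq:ext}
\begin{aligned}
\sigma^+(h)C&=C\sigma^+(t^{-1}ht)&&(h\in I^+),\\
\sigma^-(tht^{-1})C&=C\sigma^-(h)&&(h\in I^-).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:fact} and \eqref{eq:iwahori}, there is exactly one $\lambda\in\widehat I$ for which both $\Hom_{I^-}(\lambda,\sigma^-)$ and $\Hom_{I^+}(\sigma^+,\lambda)$ are non-zero. These two spaces are then lines, spanned by maps $\rho$ and $\iota$ with $\rho\iota=1$.

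Apply Lemma~\ref{lem:fact} again, with $A=I\cap t^{-1}It$, $\alpha(h)=\lambda(tht^{-1})$, $B=I^+$ and $\beta=\sigma^+$. Here $A\cap B=t^{-1}I^+t$, and $\iota C\in\Hom_{A\cap B}(\beta,\alpha)$ by \eqref{eq:ext}. Hence
\[
\iota C=\sum_jX_j\iota_j\qquad\text{with }X_j\in\cI_t(\lambda,\nu_j),\quad\iota_j\in\Hom_{I^+}(\sigma^+,\nu_j),
\]
and so $1=\sum_j(C^{-1}\rho X_j)\iota_j$. By \eqref{eq:ext}, $C^{-1}\rho X_j$ lies in $\Hom_{I^-}(\nu_j,\sigma^-)$. Choose $j$ giving a non-zero term. Then $\nu_j=\lambda$, so $\lambda$ is recurrent and fixed by $t$. Also $\rho X_j=cC\rho$ for some scalar $c\neq0$. It follows that $\rho X_j^m\neq0$ for all $m$. Thus $\rho$ does not vanish on $E_t(\lambda)$, and $\sigma_\lambda\cong\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Lemma~\ref{lem:sc}, the blocks contained in $\cC$ are indexed by $\Gsc$, and their corners $pC^*(G)p$ are one-dimensional. By Proposition~\ref{prop:periodic}, the other blocks are indexed by $W\backslash\Mper$, and $W_\lambda=W_{\sigma_\lambda}$. Their corners are given by Propositions~\ref{prop:algebra} and~\ref{prop:unitary}. Since $\pi(e_\lambda)\cH_\pi\cong\Hom_I(\lambda,\pi)$, all the assertions follow from the two consequences of Morita theory stated after Theorem~\ref{thm:blocks}.
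\end{proof}

\section{Supercuspidal representations}\label{sec:sc}

Let $G$ be as before. In this section we prove Theorem~\ref{thmC}. The two conditions defining a standard representation play separate roles. Saturation prevents the induced representation from splitting, and the absence of invariant vectors places it in $\cC$.

\subsection{Preliminaries}

Let $\theta$ be a finite-dimensional representation of $K_0$, $K_1$ or $I$, and let $\ind\theta$ be the smooth representation of $G$ compactly induced from it. It is an orthogonal direct sum of fibres $V_x$ permuted by $G$, where $x$ runs over the vertices of one type or over the edges. A $G$-map $F:\ind\theta'\to\ind\theta$ has matrix entries $F_{xy}:V'_y\to V_x$. Its \textbf{radius}
\[
r(F)=\max\{d(x,y)\mid F_{xy}\neq0\},\qquad r(0)=0,
\]
is finite, and its adjoint is again a $G$-map. When $\theta$ and $\theta'$ are irreducible, these maps are the right multiplications $\cA e_{\theta'}\to\cA e_\theta$ by elements of $e_{\theta'}\cA e_\theta$.

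For $\lambda\in\widehat I$, induction in stages gives $\ind\lambda^{(0)}=\ind\lambda=\ind\lambda^{(1)}$, the fibre at a vertex being the sum of the fibres at the edges containing it. In particular, $\ind\tau$ and the number $\dim\tau/d_i$ depend only on the packet of $\tau\in\widehat K_i$. The radius of a map, however, depends on which of the three descriptions is used.

\subsection{Reduction of the radius}

\begin{lemma}\label{lem:induced}
Let $\tau\in\widehat K_i$ and $\tau'\in\widehat K_j$. Let $F:\ind\tau'\to\ind\tau$ be a $G$-map of radius $r>0$ such that $r(F^*F)<2r$. Then $\tau=\lambda^{(i)}$ for some $\lambda\in\widehat I$, in such a way that for $d(x,y)=r$ the image of $F_{xy}$ lies in the fibre of $\ind\lambda$ at the first edge of $[x,y]$.
\end{lemma}

\begin{proof}
Let $\eta$ be an edge and let $x$ be its endpoint of type $i$. Define $V_\eta\subseteq V_x$ as the span of the images of the $F_{xy}$ such that $d(x,y)=r$ and $[x,y]$ begins with $\eta$. If $y$ and $y'$ lie at distance $r$ from $x$ in different directions, then $d(y,y')=2r$ and $x$ is the only vertex within distance $r$ of both. Hence $F_{xy}^*F_{xy'}=(F^*F)_{yy'}=0$. The spaces $V_\eta$ with $\eta\ni x$ are thus pairwise orthogonal. They are non-zero and are permuted transitively by the stabilizer of $x$. As $\tau$ is irreducible, their sum is $V_x$, and the representation $\lambda$ of $I$ on $V_\epsilon$ has the required properties.
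\end{proof}

By a projection of $\ind\theta$ we mean a self-adjoint idempotent $G$-map.

\begin{lemma}\label{lem:reduce}
Let $\tau\in\widehat K_i$ and let $P$ be a projection of $\ind\tau$ of radius $r>0$. There are $\lambda\in\widehat I$ and $j\in\{0,1\}$ such that $\tau=\lambda^{(i)}$ and such that $P$ has radius less than $r$ on $\ind\lambda^{(j)}$.
\end{lemma}

\begin{proof}
Since $P^*P=P$, Lemma~\ref{lem:induced} provides $\lambda$. Let $r'$ be the radius of $P$ on $\ind\lambda$. If $d(x,y)=r$, then $P_{xy}=P_{yx}^*$ only connects the first and last edges of $[x,y]$, which are at distance $r-1$. All other non-zero entries $P_{xy}$ have $d(x,y)\leq r-2$ by parity. Hence $r'\leq r-1$. If $r'=0$, then $P$ is scalar, which contradicts $r>0$.

For $n\in\cN$ put $\Phi(n)=P_{\epsilon,n\epsilon}\circ n\in\cI_n(\lambda,\lambda)$. Suppose that $n,n'$ have length $r'$ and that $\Phi(n)$ and $\Phi(n')$ are non-zero. We claim that $\ell(nn')<2r'$. Otherwise
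\[
0=\Phi(nn')=(P^2)_{\epsilon,nn'\epsilon}\circ nn'=\Phi(n)\Phi(n'),
\]
contrary to Lemma~\ref{lem:prod}. Taking $n=n'$ shows that $r'$ is odd. The two elements of $W$ of length $r'$ are then $s_0\cdots s_0$ and $s_1\cdots s_1$. By the claim, $\Phi$ is non-zero on the lifts of only one of them, say $w=s_j\cdots s_j$. We have $d(x_j,wx_j)=r'-1$. For $w'\in W$ of smaller length, $d(x_j,w'x_j)\leq\ell(w')+1\leq r'$. So $P$ has radius at most $r'$ on $\ind\lambda^{(j)}$.
\end{proof}

\begin{proposition}\label{prop:saturated}
If the packet of $\tau\in\widehat K_i$ is saturated, then the only projections in $e_\tau\cA e_\tau$ are $0$ and $e_\tau$.
\end{proposition}

\begin{proof}
Let $P$ be a projection of $\ind\tau$. If its radius is positive, the representation $\lambda^{(j)}$ given by Lemma~\ref{lem:reduce} is irreducible by saturation, and it lies in the packet of $\tau$. Iterating, we reach a member of the packet on which $P$ has radius $0$. By Schur's lemma, $P$ is scalar.
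\end{proof}

\subsection{Description of the supercuspidal representations}

\begin{lemma}\label{lem:con}
Let $\tau\in\widehat K_i$. Then $e_\tau\in\cC$ if and only if $\tau$ has no non-zero vector invariant under $K_i\cap\con(a)$.
\end{lemma}

\begin{proof}
Suppose that $e_\tau\notin\cC$. Then there are $\lambda\in\cR$ and a non-zero $y\in e_\tau\cA e_\lambda$. Since $y^*\cA e_\lambda$ is a non-zero right ideal of $e_\lambda\cA e_\lambda$, the space $e_\tau\cA e_\lambda$ is infinite-dimensional. Every double coset $K_igI$ contains an element $a^{-k}n$, where $k\geq0$ and $n$ is $1$ or a fixed lift of $s_0$. So for one of these two $n$, and for arbitrarily large $k$, there is a non-zero $Z_k\in\cI_{a^{-k}n}(\tau,\lambda)$. If $g\in K_i\cap\con(a)$, then $n^{-1}a^kga^{-k}n\in\ker\lambda$ for large $k$, whence $\tau(g)Z_k=Z_k$. The group $\tau(K_i\cap\con(a))$ is finite, so it fixes the image of $Z_k$ pointwise for large $k$.

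Conversely, suppose that $e_\tau\in\cC$, so that $\cJ$ annihilates $\ind\tau$. Let $v\in V_\tau\subseteq\ind\tau$ be invariant under $K_i\cap\con(a)$. Choose $U\leq I\cap\ker\tau$ tidy above. By Lemma~\ref{lem:long}, $e_Ua^kv=e_Ua^ke_Uv=0$ for some $k\geq1$. This means that $e_{U'}v=0$, where $U'=a^{-k}Ua^k$. By \eqref{eq:tidy}, the group $U'\cap K_i$ is contained in $(K_i\cap\con(a))U$, so it fixes $v$. For $g\notin K_i$, the vector $gv$ is orthogonal to $v$. Therefore
\[
0=\langle e_{U'}v,v\rangle=\frac{\vol(U'\cap K_i)}{\vol(U')}\|v\|^2,
\]
and $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
\emph{Irreducibility.} Let $\tau$ be standard. By Lemma~\ref{lem:con} and Theorem~\ref{thm:blocks}, $e_\tau$ lies in $\cC$ and $e_\tau\cA e_\tau$ is a finite-dimensional $C^*$-algebra. By Proposition~\ref{prop:saturated}, this algebra is $\C e_\tau$. So $\Ind_{K_i}^G\tau=L^2(G)e_\tau$ is irreducible and supercuspidal, by Lemma~\ref{lem:sc}.

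Conversely, suppose that $\Ind_{K_i}^G\tau$ is irreducible. It has compactly supported coefficients, so $\cJ$ annihilates it by Lemma~\ref{lem:sc}, and $e_\tau\in\cC$. If $\lambda^{(j)}$ lies in the packet of $\tau$, then $\lambda^{(1-j)}$ induces the same irreducible representation of $G$, and is therefore irreducible. Together with Lemma~\ref{lem:con}, this shows that $\tau$ is standard. In particular, being standard depends only on the packet.

\emph{Surjectivity.} Let $\pi\in\Gsc$ belong to the block $\cB\subseteq\cC$. On each $\ind\theta$, let $P$ be the projection onto the component $\cB\cdot\ind\theta$. These projections commute with all $G$-maps. Among the $\tau\in\widehat K_0\sqcup\widehat K_1$ with $P\neq0$ on $\ind\tau$, that is, those contained in $\pi$, choose one for which the radius of $P$ is smallest. If this radius were positive, Lemma~\ref{lem:reduce} would give some $\lambda^{(j)}$ on which $P$ has a smaller radius. Since $P$ respects the decomposition of $\lambda^{(j)}$ into irreducible constituents, one of these would contradict minimality. So the radius is $0$, and $P=1$ on $\ind\tau$.

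Now, among all $i$ and $\tau\in\widehat K_i$ with $P=1$ on $\ind\tau$, choose a pair minimizing $\dim\tau/d_i$. If the packet of $\tau$ contained some $\lambda^{(j)}$ with $\lambda^{(1-j)}$ reducible, any constituent of the latter would contradict minimality. So the packet is saturated. Since $e_\tau\in\cB$, Lemma~\ref{lem:con} shows that $\tau$ is standard, and $\Ind_{K_i}^G\tau\cong\pi$ by Lemma~\ref{lem:sc}.

\emph{Injectivity.} Let $\tau\in\widehat K_i$ and $\tau'\in\widehat K_j$ be standard and induce equivalent representations. Then $e_\tau$ and $e_{\tau'}$ are minimal projections of the same block. So the $G$-maps $\ind\tau'\to\ind\tau$ form a line, spanned by a unitary $F$. We argue by induction on $r=r(F)$. If $r=0$, then $i=j$ and $\tau\cong\tau'$. Let $r>0$. The entries $F_{xy}$ with $d(x,y)=r$ define a non-zero $G$-map by themselves, so $F$ has no other non-zero entries. Since $F^*F=1$, Lemma~\ref{lem:induced} gives $\tau=\lambda^{(i)}$, and shows that $F$ has radius $r-1$ as a map into $\ind\lambda^{(1-i)}$. By saturation, $\lambda^{(1-i)}$ lies in the packet of $\tau$. By induction, it lies in the packet of $\tau'$.
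\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
The trivial representation of $I$ is recurrent and corresponds to the trivial representation of $M$. The representations belonging to its block are those with a non-zero $I$-invariant vector, that is, the non-cuspidal ones. So 3 implies 1 by Theorems~\ref{thmB} and~\ref{thmC}, and 1 clearly implies 2. If 3 fails, Theorem~\ref{thmB} provides uncountably many cuspidal representations. As $L^2(G)$ is separable, only countably many of them can be square-integrable.
\end{proof}

\section{Multiplicities are bounded by dimensions}\label{sec:mult}

We now apply the classification to prove Theorem~\ref{thmA}. For the blocks contained in $\cJ$ there is a finer bound, valid for both $K_0$ and $K_1$.

\begin{proposition}\label{prop:mult}
Let $\pi$ be an irreducible representation, or an algebraically irreducible smooth representation, that contains some $\lambda\in\cR$. For $i\in\{0,1\}$ and $\tau\in\widehat K_i$,
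\[
[\pi|_{K_i}:\tau]\leq\sum_{\sigma\in W\sigma_\lambda}[\tau|_M:\sigma]\leq\dim\tau .
\]
\end{proposition}

\begin{proof}
Denote the middle sum by $D$; clearly $D\leq\dim\tau$. Let $\langle t\rangle$ be the subgroup of elements of even length of $W_\lambda$, and let $u\in e_\lambda\cA e_\lambda$ correspond to $t$. The range of $\pi(e_\lambda)$ is an irreducible $W_\lambda$-module, hence finite-dimensional. So it contains an eigenvector $v$ of $u$, with eigenvalue $\zeta$ say. Put $Y=e_\tau\cA e_\lambda$. As $v$ is cyclic, $Yv$ is dense in the range of $\pi(e_\tau)$, and equal to it in the smooth case. It thus suffices to show that $m\leq D$ whenever $y_1,\dots,y_m\in Y$ are such that $y_1v,\dots,y_mv$ are linearly independent.

Right multiplication by $u-\zeta$ is injective on $Y$. Indeed, if $y(u-\zeta)=0$, then $y^*y(u-\zeta)=0$ in $\C[W_\lambda]$, which is a free $\C[u,u^{-1}]$-module. So $y^*y=0$ and $y=0$.

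It follows that the elements $y_ju^k$, with $1\leq j\leq m$ and $k\in\Z$, are linearly independent. Otherwise there would be a relation $\sum_jy_jp_j(u)=0$ with polynomials $p_j$ that are not all zero. After division by a power of $u-\zeta$, some $p_j(\zeta)$ would be non-zero, and applying the relation to $v$ would give a contradiction.

Let $l=\ell(t)$, and let $c$ be an integer bounding $\ell$ on the supports of the $y_j$. For $q\geq1$, let $Y_q$ be the space of elements of $Y$ supported in $\{\ell\leq ql+c\}$. By Proposition~\ref{prop:algebra}, it contains the $y_ju^k$ with $|k|\leq q$. Hence
\[
\dim Y_q\geq(2q+1)m.
\]

To bound this dimension from above, choose $n_0,n_1,\ldots\in\cN$ so that $n_0\epsilon,n_1\epsilon,\dots$ are the successive edges of the half-line of $\Sigma$ that starts at $x_i$ and contains $\epsilon$. The set $\{\ell\leq ql+c\}$ is covered by the double cosets $K_in_kI$ with $k\leq ql+c$. Since $K_i\cap n_kIn_k^{-1}=I\cap n_kIn_k^{-1}$, we may apply \eqref{eq:Mbound} to the constituents of $\tau|_I$. This gives
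\[
\dim\cI_{n_k}(\tau,\lambda)\leq[\tau|_M:n_k\sigma_\lambda].
\]
Any $l$ consecutive elements $n_k$ represent the $l$ cosets of the normal subgroup $\langle t\rangle$ of $W$. Since $[W_\lambda:\langle t\rangle]\leq2$, each element of $W\sigma_\lambda$ occurs at most twice among the corresponding $n_k\sigma_\lambda$. Therefore $\dim Y_q\leq2(q+c+1)D$. Letting $q\to\infty$, we get $m\leq D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $d=\max(d_0,d_1)=\vol(K)$. We claim that
\begin{equation}\label{eq:final}
[\pi|_{K_i}:\tau]\leq\frac{d}{d_i}\dim\tau\qquad\text{for all }i\in\{0,1\}\text{ and }\tau\in\widehat K_i.
\end{equation}
If $\pi$ contains a recurrent representation, this follows from Proposition~\ref{prop:mult}. Otherwise $\pi$ belongs to a block contained in $\cC$. By Theorem~\ref{thmC}, there is then a standard $\tau'\in\widehat K_j$ such that $\pi$ is $L^2(G)e_{\tau'}$, or $\cA e_{\tau'}$ in the smooth case. The multiplicity of $\tau$ is $m=\dim e_\tau\cA e_{\tau'}$, which is finite. As $e_{\tau'}\cA e_{\tau'}=\C e_{\tau'}$, this space has a basis $y_1,\dots,y_m$ with $y_k^*y_l=\delta_{kl}e_{\tau'}$. Then $e_\tau-\sum_ky_ky_k^*$ is a projection, so its value at $1$ is non-negative. This reads
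\[
m\,\frac{\dim\tau'}{d_j}\leq\frac{\dim\tau}{d_i},
\]
and \eqref{eq:final} follows.

The group $K$ is conjugate to some $K_i$ with $d_i=d$, so \eqref{eq:final} gives the first inequality of the theorem. A compact open subgroup $U$ fixes a vertex, so up to conjugation $U\leq K_i$ for some $i$. Then
\[
\dim\cH_\pi^U\leq\frac{d}{d_i}\sum_{\tau\in\widehat K_i}\dim\tau\,\dim V_\tau^U=\frac{d}{d_i}[K_i:U]=\frac{\vol(K)}{\vol(U)}.\qedhere
\]
\end{proof}

\begin{remark}
For the maximal compact subgroup of smaller volume, we do not know whether the factor $d/d_i$ in \eqref{eq:final} can be removed. By the proof above, it can only be needed for supercuspidal representations induced from a standard representation of dimension less than $d/d_i$.
\end{remark}

\end{document}
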